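# Arcs and Fibers in Neutral Quadratic Julia Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Julia set of every quadratic polynomial with an irrationally indifferent fixed point is arcwise connected, with no condition on the rotation number. In particular, any two points of a quadratic Cremer Julia set are joined by exactly one arc, although such a set is never locally connected. The proof rests on a description of fibers. Outside the iterated preimages of the Mother Hedgehog all fibers are trivial, and the impression of every external ray is either a point or lies in a bounded number of these preimages. The analytic input is the uniform bound of Dudko and Lyubich for Siegel disks.

## 1. Introduction

Let $f$ be a quadratic polynomial with a fixed point of multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational. If this is a Cremer point, then the Julia set is not locally connected (Douady and Sullivan), and the same happens for some Siegel disks (Herman). Carathéodory's theorem then gives no information, and a basic question remains: can any two points of the Julia set be joined by an arc? Milnor's list [Mi] asks for one such arc, from the Cremer point to its other preimage, and for a topological model of the whole set.

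We show that the answer is yes for every $\theta$ (Theorem 6.2). We also show that local connectivity can fail only on the iterated preimages of the Mother Hedgehog, and that every nontrivial impression lies in boundedly many of them (Corollary 6.4). We treat fixed points only, and we do not give a complete model of the topology near these preimages.

For almost every $\theta$, the Julia set is locally connected by Petersen [Pe] and Petersen and Zakeri [PZ]. On the Cremer side, Sørensen [Sø] constructed rays that do not land, and Blokh, Buff, Chéritat and Oversteegen [BBCO] found degenerate impressions for a special class of rotation numbers. The postcritical set is now well understood. Cheraghi [Ch] and Shishikura and Yang [SY] described it for $\theta$ of high type, and Dudko and Lyubich [DL1, DL2] and Lim [Li] did so in general. The star-like structure in [DL1] already supplies Milnor's particular arc. Dudko and Lim [DLi] bound the geometry of the individual preimages of the hedgehog, and such bounds are used in [DLL]. Our Proposition 5.3 belongs to this circle of results, and we claim no priority for it. Arcwise connectivity needs control over the rest of the Julia set: infinite chains of preimages, and points that might accumulate on the hedgehog without belonging to any chain. To our knowledge, this control is new.

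The strategy is Schleicher's [Sch, Proposition 4.1 and Theorem 5.6]. One removes an invariant set containing the critical orbit and uses hyperbolic contraction in the complement to show that the fibers elsewhere are trivial. Arcs are then built by crossing the remaining sets along arcs that are already known. In our situation no rational ray pairs are available, and orbits can stay near the invariant set for arbitrarily long times, where the contraction is weak. We therefore work with Pérez-Marco's circle map on the prime ends of the hedgehog [PM]. The recursion behind Lemma 5.1 is that of Petersen's puzzle [Pe]; see also Yampolsky [Ya].

Section 2 collects the results we quote and sets up the coordinate outside the hedgehog. Sections 3 and 4 establish bounded geometry at the critical point, first on the circle and then in the plane. Section 5 contains the contraction argument. Section 6 draws the conclusions about fibers and arcs.

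## 2. Hedgehogs and the Outer Coordinate

Let $f(z)=z^2+\kappa$ have the fixed point $\alpha$ of multiplier $e^{2\pi i\theta}$, with Julia set $J$ and filled-in Julia set $K$. Let $q_m$ be the continued fraction denominators of $\theta$, and put $\eta_m=\operatorname{dist}(q_m\theta,\mathbb Z)$. We use the following standard facts.

- $\operatorname{dist}(s\theta,\mathbb Z)\ge\eta_m$ for $0<s<q_{m+1}$.
- $\eta_m\ge2\eta_{m+2}$, $\;q_{m+2}\ge 2q_m$, and $q_1+\dots+q_m\le q_m+q_{m+1}$.
- Any $q_m+q_{m+1}$ consecutive points of an orbit of the rotation meet every closed interval of length $\eta_m$.

Constants, including those implicit in $\lesssim$, $\asymp$ and "bounded", may depend on $\theta$ and on parameters fixed beforehand. They never depend on a level $m$ or on a number of iterates.

**Theorem 2.1 (Mother Hedgehog; [DL1, Theorem 1.2 and §1.2], [DL2]).**
*There is a full continuum $H$ containing $\alpha$ and $0$ such that $f\colon H\to H$ is a homeomorphism. It is a union of arcs $A_\varphi$ that start at $\alpha$ and are otherwise disjoint, indexed by a set of angles, with $f(A_\varphi)=A_{\varphi+\theta}$. If $\theta_n$ is obtained from $\theta$ by replacing all partial quotients after the $n$-th by $1$, then the closed Siegel disks for $\theta_n$ converge to $H$ in the Hausdorff metric.*

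**Theorem 2.2 (Uniform Bounds; [DL1, Theorem 1.1]).**
*Let $\theta$ be of bounded type, with Siegel disk $Z$. Let $I\subset\partial Z$ be the combinatorially shorter interval between $z$ and $f^{q_m}(z)$, and let $3I$ be its union with the two adjacent intervals of this kind. Then the curves outside $Z$ that join $I$ to $\partial Z\setminus 3I$ have extremal width bounded by an absolute constant.*

By Theorem 2.1, $\alpha$ is the only periodic point in $H$, and $H\cap-H=\{0\}$. We write $p_t=(f|_H)^t(0)$ for $t\in\mathbb Z$.

Following [DLi], we call $H$ the *hoglet* of generation $0$, and the components of $f^{-(k-1)}(-H)$ the hoglets of generation $k$. All are homeomorphic to $H$. The full continuum $T_k=f^{-k}(H)$ is the union of the hoglets of generations at most $k$. A Siegel disk, if there is one, lies in $H$. So $T=\bigcup T_k$ contains the interior of $K$ and is dense in $K$.

Put $\Omega_k=\mathbb C\setminus T_k$ and $\Omega=\Omega_0$. On bounded sets, the hyperbolic density of $\Omega_k$ is comparable to $1/\operatorname{dist}(\cdot,T_k)$, uniformly in $k$. Hence points at bounded hyperbolic distance have comparable distances to $T_k$, and to each given point of $T_k$.

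Let $\pi\colon\mathbb H\to\Omega$ be a universal covering with deck group $\mathbb Z$. The inverse of $f$ lifts to a conformal isomorphism $G\colon\mathbb H\to\pi^{-1}(\Omega_1)$ with
$$f\circ\pi\circ G=\pi,\qquad G(w+2)=G(w)+1,\qquad \pi G(w+1)=-\pi G(w).$$

**Proposition 2.3 (Real Bounds).**
*For suitable $\pi$ and $G$, there is a homeomorphism $g$ of $\mathbb R$ that lifts a circle map conjugate to the rotation by $\pm\theta$, such that $G$ extends continuously to $(v,v+1)$, where $v=g(0)$, and equals $g^{-1}$ there. Call lengths in the rotation coordinate* combinatorial. *Then any two adjacent intervals of combinatorial length $\eta_m$ have comparable Euclidean lengths.*

*Proof.* Consider first $\theta_n$. The Siegel disk is a Jordan domain, $g$ is the lift of $f$ on its boundary, and we normalize by $\pi(0)=0$. Comparing Green's functions gives $\operatorname{Im}G(w)\ge\frac12\operatorname{Im}w$, so $g$ is $2$-Lipschitz. An interval of combinatorial length at least $\xi$ therefore has length at least $c(\xi)$, since boundedly many of its forward images cover the circle.

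In particular, the complement of $3I$ is not short when $m$ is large. So Theorem 2.2 says that neither neighbor of $I$ is much shorter than $I$. This is the asserted comparability, with constants independent of $n$. Since $\eta_m\ge 2\eta_{m+2}$, it also makes the lengths of these intervals decay geometrically in $m$.

The conjugacies to the rotations and their inverses are thus equicontinuous in $n$. Along a subsequence, the maps $g$ converge uniformly and the maps $\pi$ converge by Carathéodory's kernel theorem. The maps $G$, extended by reflection across $(v,v+1)$, converge as well. ∎

Write $v_t=g^t(0)$. These points are taken modulo $1$, and in local statements we use the nearest lifts.

The *$m$-neighborhood* of $x\in\mathbb R$ is the open interval of combinatorial radius $\eta_m$ about $x$. Let $\ell_m(x)$ be the distance from $x$ to its complement. By Proposition 2.3,
$$\ell_{m+1}\le\ell_m,\qquad \ell_{m+2}\le(1-c)\ell_m,$$
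and $\ell_m(x)\asymp\ell_m(x')$ whenever the combinatorial distance of $x$ and $x'$ is $O(\eta_m)$. Put
$$w_m(x)=x+i\ell_m(x),\qquad w_m=w_m(0),\qquad a_m=\ell_m(0),\qquad b_m=\ell_m(v).$$

**Branches.** The map $G$ is real on the *even* intervals $(v+2j,v+2j+1)$, so the cluster values of $\pi G$ there lie in $H$. On the *odd* intervals $(v+2j-1,v+2j)$ they lie in $-H$.

A *step* is a map $G(\cdot+j)+j'$ with $j,j'\in\mathbb Z$. A *branch* $\Phi$ of length $k$ is a composition of $k$ steps, and $\Phi_t$ denotes the first $t$ of them. Then $\pi\Phi$ is a universal covering of $\Omega_k$, and $f^k\pi\Phi=\pi$. We ignore integer translations between steps.

A real point $x$ *survives* the step $G(\cdot+j)+j'$ if $x+j$ is in an even interval, and *dies* if $x+j$ is in an odd one. A point other than $v_1,\dots,v_t$ survives exactly one branch of length $t$, which agrees with $g^{-t}$ near that point. By reflection, a branch extends univalently across any interval that survives it.

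**Boxes.** Let $\gamma=G(v+\frac12+i\mathbb R_+)$, and let $\Lambda$ be the closed region in $\mathbb H$ between $\gamma-1$ and $\gamma$. Since $G$ maps the strip $v-\frac32\le\operatorname{Re}w\le v+\frac12$ into $\Lambda$, the function $G(w)-w/2$ is bounded.

Fix a large $R$. The *box* centered at $x$ is
$$\{|\operatorname{Re}w-x|\le R,\ 0<\operatorname{Im}w\le R\},$$
and its *base* is $[x-R,x+R]$. We choose $R$ so that $K\setminus H\subset\pi\{\operatorname{Im}w<R\}$, and so that for each $w$, the map $G$ sends the box centered at $\operatorname{Re}w$ into the box centered at $\operatorname{Re}G(w)$, at distance at least $1$ from its vertical sides.

**Lemma 2.4 (Distance to Hoglets).**
*There are numbers $\varepsilon_k\downarrow0$ with the following properties, for every branch $\Phi$ of length $k$ and every $w$ in a box.*

*(a) $\pi\Phi$ maps the hyperbolic ball of radius $r$ about $w$ to a set of diameter at most $C(r)\varepsilon_k$.*

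*(b) Suppose that an interval $I$ survives $t$ steps and, if $t<k$, dies in the next one. Then the cluster set of $\pi\Phi$ on $I$ lies in one hoglet $B$ of generation $k-t$. If $I$ has harmonic measure at least $\omega$ at $w$, then $\operatorname{dist}(\pi\Phi(w),B)\le C(\omega)\varepsilon_k$.*

*Proof.* Let $\varepsilon_k$ be the supremum of $\operatorname{dist}(z,T_k)$ over $f^{-k}(\pi\{\operatorname{Im}w\le R\})$. It tends to $0$ because $T$ is dense in $K$. This gives (a). The cluster set in (b) is connected, and it lies in $H$ or in $f^{-(k-t-1)}(-H)$. The last assertion is Beurling's estimate in the simply connected domain $\Omega_k\cup\{\infty\}$. ∎

## 3. Bounded Geometry on the Circle

Let $u_m$ be the lift of $v_{-q_m}$ nearest to $0$, and let $I_m$ be the interval between $0$ and $u_m$. Let $\Psi_m$ be the branch of length $q_m$ that $0$ survives, with $\Psi_m(0)=u_m$. Let $\Theta_m$ consist of its first $q_m-1$ steps, with $\Theta_m(v_{q_m})=v$. The order of points under a rotation gives the following.

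- The branch $\Theta_{m+1}$ is survived by $I_m$, by an interval of combinatorial length $\eta_m$ beyond $0$, and by one of combinatorial length $\eta_{m+1}$ beyond $u_m$.
- The point $v_{q_{m+1}}$ lies in $I_m$. The part of $I_m$ between $0$ and $v_{q_{m+1}}$ is mapped by $\Psi_{m+1}$ onto $I_{m+1}$. The rest of $I_m$ dies in the last step.

**Lemma 3.1 (Geometry at the Critical Point).**
*We have $a_{m+1}\asymp a_m\asymp\ell_{m+1}(u_m)$ and $b_{m+1}\asymp b_m$. On even intervals,*
$$G'(x)\operatorname{dist}(x,v+\mathbb Z)\asymp\operatorname{dist}(G(x),\mathbb Z).\tag{3.1}$$
*Every sufficiently small semicircle about $0$ meets $\mathbb H\setminus G(\mathbb H)$.*

*Proof.* The $G$-preimage of a small semicircle in $G(\mathbb H)$ is a crosscut enclosing $[v-1,v]$. If arbitrarily small such semicircles existed, then $G$ would tend to $0$ on that whole interval, which is impossible.

Suppose $a_m$ is much smaller than $a_{m-1}$. Put $r_1=Ca_m$, $r_2=ca_{m-1}$ and $L=\log(r_2/r_1)$. By Proposition 2.3,
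$$|g^{q_m}(\pm r_2)-v_{q_m}|\lesssim r_2,\qquad |g^{q_m}(\pm r_1)-v_{q_m}|\gtrsim r_1 .$$
Now $g=\Theta_m\circ g^{q_m}$, and $\Theta_m$ is univalent on $D(0,a_{m-1})$. So Koebe's theorem gives
$$|g(\pm r_2)-v|\lesssim e^L\,|g(\pm r_1)-v|.$$

Each semicircle of radius $r\in[r_1,r_2]$ contains two disjoint arcs in $G(\mathbb H)$, one starting at $r$ and one at $-r$, that end on $\mathbb H\setminus G(\mathbb H)$. Their $G$-preimages join a lift of $g(\pm[r_1,r_2])$ to the complement of the even interval containing it. So each of the two families of arcs has extremal length at least $\pi/(L+C)$. The series law gives $\pi/L\ge2\pi/(L+C)$. Hence $L$ is bounded and $a_m\asymp a_{m-1}$.

The interval from $0$ to $v_{q_m}$ and both of its neighbors of combinatorial length $\eta_m$ survive $\Theta_m$. By Koebe's theorem, $\Theta_m'(0)\asymp b_m/a_m$. Now apply the same theorem to the intervals at combinatorial distances between $\eta_m$ and $2\eta_m$ from an end of an even interval. It shows that $G'\asymp a_m/b_m$ on them. Thus $\Psi_m'(0)\asymp1$.

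Since $\Psi_m$ is univalent on $D(0,a_m)$ and $a_{m+1}\asymp a_m$, we obtain $\ell_{m+1}(u_m)\asymp a_m$. So $\Theta_{m+1}$ has Koebe space at both ends of $I_m$, and its distortion on $I_m$ is bounded. This gives $b_{m+1}/b_m\asymp a_{m+1}/a_m$. Finally, (3.1) follows from the estimate for $G'$ and Koebe's theorem. ∎

For $\tau>0$, call $z\in\mathbb H$ *flat* if $\operatorname{Im}z\le\tau\operatorname{dist}(\operatorname{Re}z,\mathbb Z)$, and *steep* otherwise.

**Corollary 3.2 (Flat and Steep Points).**
*There is $\tau_0>0$ such that the following hold for $\tau\le\tau_0$.*

*(a) Let $z$ be flat, and let $x$ be the point of an even interval with $G(x)=\operatorname{Re}z$. Then $z=G(w)$ with $|w-x|\le C\tau\operatorname{dist}(x,v+\mathbb Z)$, where $C$ does not depend on $\tau$.*

*(b) If $G(w)$ is steep and lies in a box, then the hyperbolic derivative satisfies $\|DG(w)\|\le\lambda(\tau)<1$.*

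*Proof.* Part (a) is (3.1) together with Koebe's theorem. By (a), all points of $\mathbb H\setminus G(\mathbb H)$ are steep. Since this set meets every small semicircle about an integer, each steep point of a box is at bounded hyperbolic distance from it. This implies (b). ∎

**Lemma 3.3 (Quasisymmetric Iterates).**
*Fix $A$. For $|t|\le Aq_{m+1}$, the maps $g^t$ are uniformly quasisymmetric on intervals of combinatorial length at most $A\eta_m$. The maps $g^{q_m}$ are uniformly quasisymmetric on $\mathbb R$.*

*Proof.* By Lemma 3.1 and Koebe's theorem, $g^{-1}$ is quasisymmetric. Let $M$ and $M'$ be adjacent intervals of equal length within an interval of the given kind. By Proposition 2.3, we can attach to the other end of $M$ an interval of length $\gtrsim|M|$ and combinatorial length $O(\eta_m)$. The hyperbolic length of $M$ in the union of the three intervals is bounded.

If the union avoids $v+\mathbb Z$, then $g^{-1}$ does not increase this length, by the Schwarz lemma in the slit plane. Only boundedly many of its first $Aq_{m+1}$ preimages meet $v+\mathbb Z$, and for those we use quasisymmetry. Hence $|g^{-t}M'|\gtrsim|g^{-t}M|$ for $0\le t\le Aq_{m+1}$. Exchanging $M$ and $M'$ proves the first claim for negative iterates. Taking inverses proves it for positive ones.

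The second claim follows from the first. Indeed, by Proposition 2.3, $g^{q_m}$ changes the length of any interval of combinatorial length at least $\eta_m$ by a bounded factor. ∎

We record two consequences, for $|t|\le Aq_{m+1}$. First,
$$\ell_{m+1}(v_t)\asymp\ell_m(v_t).\tag{3.2}$$
Second, suppose the $m$-neighborhood of $x$ survives a branch $\Phi$ of length $t$. Then $\Phi$ is univalent on $D(x,\ell_m(x))$, and
$$\Phi'(x)\asymp\frac{\ell_m(\Phi x)}{\ell_m(x)},\qquad d_{\mathbb H}\bigl(\Phi(w_j(x)),w_j(\Phi x)\bigr)\le C\quad(j\ge m).\tag{3.3}$$

## 4. Bounded Geometry in the Plane

The outer coordinate does not see how fjords of $H$ are placed in the plane. In this section we show that they cannot bring the critical orbit too close to $0$.

Let $S=i(0,R]$ and $\delta_m=|\pi(w_m)|$.

**Lemma 4.1 (Access to the Critical Point).**
*On any fixed hyperbolic neighborhood of $S$, we have $\operatorname{dist}(\pi(w),H)\asymp|\pi(w)|$. Moreover, $\delta_{m+1}\asymp\delta_m$, and $\delta_n\lesssim\mu^{n-m}\delta_m$ for $n\ge m$, with some $\mu<1$. In particular, the part of $\pi(S)$ below $w_m$ has length $\lesssim\delta_m$ and ends at $0$.*

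*Proof.* By (3.1), both $G(v+ib_m)$ and $G(v-1+ib_m)$ are at bounded distance from $w_m$. Their projections are $\zeta_m$ and $-\zeta_m$, where $\zeta_m=\pi G(v+ib_m)$. So these two points are joined in $\Omega$ by an arc $\sigma$ of bounded hyperbolic length, and
$$|\zeta_m|\lesssim\operatorname{dist}(\zeta_m,H)\le|\zeta_m|.$$
Since $a_{m+1}\asymp a_m$, this proves the first two assertions. It also shows $\delta_m\to0$.

The loop $\sigma\cup-\sigma$ has odd winding number about $0$. Consider the curve $\pi G(v+iy)$ for $0<y\le b_{m+N}$, with $N$ large. Both this curve and its negative miss $\sigma$, and it tends to $0$. So it is enclosed by the loop, and $\delta_n\lesssim\delta_m$ for $n\ge m$.

The disks $D(\pi(w_m),c\delta_m)$ have bounded overlap. Hence only boundedly many $\delta_m$ lie in any interval $[r,2r]$. Together, these two facts give the geometric decay. ∎

Define the open neighborhoods
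$$U_m(\epsilon)=H\cup\pi\{x+iy:\ y<\epsilon\,\ell_m(x)\},\qquad U_m=U_m(1).$$
For $t>0$, let $\phi_t$ be equal to $f^t$ on $H$, and to the projection of the Beurling–Ahlfors extension of $g^t$ on $\Omega$. We normalize this extension so that the identity extends to the identity. The maps $\phi_t$ have four properties.

1. *They are homeomorphisms of $\mathbb C$.* By (3.1), for $v\le\operatorname{Re}w\le v+1$ and $\operatorname{Im}w\le1$, the point $\phi_1^{-1}(\pi w)$ is at bounded hyperbolic distance from $\pi G(w)$. So as $z\to z_0\in H$, every limit of $\phi_1^{-1}(z)$ is a preimage of $z_0$ in $H$, and that preimage is unique. This settles $t=1$. For each fixed $t$, the map $\phi_t$ is at bounded hyperbolic distance from $\phi_1^t$ on $\Omega$.

2. *For $t\le q_{m+1}$, the dilatation of $\phi_t$ on $U_m$ is bounded, and $\pi w_j(x)$ is sent to within bounded distance of $\pi w_j(g^tx)$ for $j\ge m$.* On $\Omega$ this is Lemma 3.3, since the extension at $x+iy$ depends only on the values in $[x-y,x+y]$. Across $H$ we use Rickman's argument. The function $\phi_t-f^t$ is continuous, vanishes on $H$, and has square integrable derivatives off $H$. It therefore lies in $W^{1,2}_{\rm loc}$, with derivative zero almost everywhere on $H$.

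3. *The map $\phi_{q_m}$ has bounded dilatation on all of $\mathbb C$, and it moves points outside $U_m$ by a bounded hyperbolic distance.* This follows in the same way from Lemma 3.3 and Proposition 2.3.

4. *The only fixed point of $\phi_t$ is $\alpha$.* On $H$ this is Theorem 2.1. On $\Omega$, the horizontal displacement is an average of $g^t(x)-x$, and this function lies strictly between two consecutive integers.

**Proposition 4.2 (Separation of the Critical Orbit).**
*There is $c>0$ such that, for all $m$, the disk $D_m=D(0,c\delta_m)$ lies in $U_m$ and contains no $p_t$ with $0<|t|\le q_{m+1}$.*

*Proof.* We first prove the following claim.

*Claim. If $0<t\le q_{m+1}$ and $\phi=\phi_t$ has bounded dilatation on $D(0,\rho)$, where $\rho\le\min(\delta_m,|\alpha|)$, then $|p_{\pm t}|\gtrsim\rho$.*

Suppose that one of $|p_{\pm t}|$ equals $\epsilon\rho$, with $\epsilon$ small. For $C\epsilon\rho\le r\le\rho/2$, the disk $D(0,r)$ meets its image. Neither closed disk contains the other, by Brouwer's theorem and property 4. So their boundaries meet.

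By quasisymmetry, the image of the circle $|z|=r$ is roughly round about $\phi(0)$, and $0$ is close to its center. Therefore
$$|\phi(z)|\asymp|z|\qquad\text{for }C\epsilon\rho\le|z|\le\rho/2.$$

Choose levels $m<j<j'$ with $\delta_j\asymp\epsilon^{1/3}\rho$ and $\delta_{j'}\asymp\epsilon^{2/3}\rho$. By Lemma 4.1, $j'-j\asymp\log(1/\epsilon)$, and $j-m$ is large. Fix an integer $M$, and assume $\epsilon$ is small in terms of $M$. Iterating $\phi$ and using property 2, we find for $1\le s\le M$ that
$$|\pi w_j(v_{st})|\asymp_M\delta_j,\qquad |\pi w_{j'}(v_{st})|\asymp_M\delta_{j'}.$$

For each such $s$, consider the radial segments of the sector
$$\{v_{st}+re^{i\vartheta}:\ \ell_{j'}(v_{st})<r<\ell_j(v_{st}),\ |\vartheta-\pi/2|<\pi/4\}.$$
Since $Mt\le q_{j+1}$, estimate (3.2) with $A=1$ shows that they have extremal width at least $c/\log(1/\epsilon)$, with $c$ independent of $M$. The $M$ sectors have disjoint projections, because $j-m$ is large.

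All the projected segments cross one round annulus about $0$ of logarithmic width $\frac13\log(1/\epsilon)-C(M)$. Hence
$$\frac{cM}{\log(1/\epsilon)}\le\frac{2\pi}{\frac13\log(1/\epsilon)-C(M)} .$$
This is false for large $M$ and small $\epsilon$. The claim follows.

By property 3, the claim applies to $\phi=\phi_{q_m}$ and gives $|\phi(0)|\gtrsim\delta_m$. Suppose that $z\notin U_m$ and $|z|\le\epsilon\delta_m$. Property 3 gives
$$|\phi(z)|\lesssim\epsilon\delta_m,\qquad |\phi(\pi w_m)|\lesssim\delta_m .$$
By quasisymmetry, $|\phi(0)-\phi(z)|/\delta_m$ then tends to $0$ with $\epsilon$. This is a contradiction for small $\epsilon$. Thus $U_m$ contains a disk about $0$ of radius comparable to $\delta_m$. By property 2, the claim now applies on this disk to every $t\le q_{m+1}$. ∎

**Lemma 4.3 (Deep Points Stay Deep).**
*There is $\epsilon_*>0$ such that $f^s(U_m(\epsilon_*))\subset U_m$ for all $m$ and $0\le s\le6q_{m+1}$.*

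*Proof.* Choose $n=m+O(1)$ so that $q_{n+1}>6q_{m+1}$ and $\phi_s(U_n)\subset U_m$. We first show that, for some $c'>0$,
$$f^s(D(0,c'\delta_m))\subset U_m.\tag{4.1}$$

The Jordan domain $V=\phi_s(D_n)\subset U_m$ contains $p_s$. By Proposition 4.2, it contains none of the critical values $p_1,\dots,p_{s-1}$ of $f^{s-1}$. So $f^{s-1}$ has an inverse branch $\chi$ on $V$ with $\chi(p_s)=p_1$.

Choose $j=n+O(1)$ so that the part of $S$ below $w_j$ projects into $\frac12D_n$. Along the $\phi_s$-image of this curve, $\chi$ is given by the branch of length $s-1$ that $v_s$ survives. Indeed, both lift the curve to a curve ending at $p_1$. By (3.3), the point $\chi\phi_s(\pi w_j)$ is at bounded hyperbolic distance from $\pi w_j(v)=f(\zeta_j)$. Its distance to $p_1$ is therefore comparable to $\delta_m^2$.

Since $\chi\phi_s$ has bounded dilatation on $D_n$, the set $\chi(V)$ contains a disk about $p_1$ of radius comparable to $\delta_m^2$. This proves (4.1).

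Now let $w=x+iy$ with $y<\epsilon_*\ell_m(x)$, and let $\epsilon_*\ll\epsilon_1\ll1$.

Suppose first that no $v_{-i}$ with $0\le i<s$ is within $\epsilon_1\ell_m(x)$ of $x$. Then the $g^s$-image of this neighborhood of $x$ survives a branch of length $s$. Koebe's theorem and Lemma 3.3 give $f^s(\pi w)\in U_m$.

Otherwise, take such an $i$. The $n$-neighborhood of $0$ survives a branch of length $i$. So by (3.2) and (3.3), $f^i(\pi w)=\pi(w')$ with $|w'|\lesssim\epsilon_1a_m$. There are two possibilities.

- If $w'$ is steep for $\tau_0$, then $|\pi w'|<c'\delta_m$ by Lemma 4.1, and (4.1) applies.
- If $w'$ is flat for $\tau_0$, then Corollary 3.2(a) gives $f(\pi w')=\pi(w'')$, where $|w''-v|/b_m$ tends to $0$ with $\epsilon_1$. The $n$-neighborhood of $v_{s-i}$ survives a branch of length $s-i-1$. So (3.3) again gives $f^s(\pi w)\in U_m$. ∎

## 5. Contraction and Shrinking of Pieces

Steps contract at steep points. Our next task is to show that an orbit which avoids steep points for a long time must end up very close to the real line.

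Let $I_m^+$ be $I_m$ prolonged beyond $u_m$ by $\frac12\ell_{m+1}(u_m)$. Let $Z_m$ be the set of flat points with real part in $I_m^+$. By Lemma 3.1, $\Theta_{m+1}$ is univalent on a $ca_m$-neighborhood of $I_m^+$, with derivative comparable to $b_m/a_m$. Fix $m_0$ so that the image of this neighborhood is within $\frac14$ of $v$ for $m\ge m_0$.

Let $L_0$ be an integer, to be chosen below, and let $n\ge m_0+2$. An *$n$-passage* is a branch $W$ of length $L_0+q_{m_0+1}+\dots+q_n$, together with a real point $x$ that survives it and is sent into the interior of $I_n$. By the description at the start of Section 3,
$$W=\Psi_n\circ\dots\circ\Psi_{m_0+1}\circ W_0,$$
where $W_0$ has length $L_0$. The point $W_0(x)$ lies in a fixed compact part of the interior of $I_{m_0}$. For large $n$, a passage has length at most $3q_{n+1}$.

**Lemma 5.1 (Passages).**
*There is $L_0$ such that the following holds for all small $\tau$. Let $(W,x)$ be an $n$-passage, and let $w$ lie in a box whose base contains $x$. Then at least one of these alternatives holds:*

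*(a) the orbit of $w$ is steep after one of the first $L_0$ steps;*

*(b) at the end of some block $\Psi_j$, the orbit of $w$ is at a steep point of $\Lambda$;*

*(c) $W(w)\in Z_n$.*

*Proof.* Assume (a) fails. By Corollary 3.2(a), during the first $L_0$ steps the orbit of $w$ is within $C\tau$ of real points $x_t'$ that survive the next step. Moreover, the image of $x'_t$ is within $C\tau$ of $x'_{t+1}$.

Let $x_t$ be the orbit of $x$. Both $x_t$ and $x_t'$ survive the same step, so the number $d_t$ of points of $v+\mathbb Z$ between them is even. The step reduces their combinatorial distance by exactly $d_t/2$. Passing to $x'_{t+1}$ changes it by $o(1)$ as $\tau\to0$.

As long as this distance exceeds a given $\xi>0$, minimality of the rotation forces $d_t\ne0$ at bounded time intervals. The initial distance is bounded. So for suitable $L_0$ and small $\tau$, the final distance is less than $2\xi$. Taking $\xi$ small gives $W_0(w)\in Z_{m_0}$.

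Now let $z\in Z_m$. The point $\Theta_{m+1}(z)$ is within $C\tau b_m$ of the interval $\Theta_{m+1}(I_m^+)$, which contains $v$ and has the endpoint $e=\Theta_{m+1}(0)$. The last step of $\Psi_{m+1}$ is $G$ or $G(\cdot-1)$, so $\Psi_{m+1}(z)\in\Lambda$.

If this point is steep, we have (b). If it is flat, then by Corollary 3.2(a), its real part is the image of a surviving point $x'$ within $C\tau b_m$ of $\Theta_{m+1}(z)$. This point $x'$ is on the same side of $v$ as $e$, and at most $C\tau b_m$ beyond $e$. By (3.1), its image lies in $I_{m+1}$ or at most $C\tau a_m$ beyond $u_{m+1}$. So $\Psi_{m+1}(z)\in Z_{m+1}$, and induction finishes the proof. ∎

We now fix $\tau$, small enough for Lemma 5.1, for the inclusion $\pi(Z_m)\subset U_m(\epsilon_*)$, and for one further use in Proposition 5.3. Let $\Sigma$ be a fixed hyperbolic neighborhood of $S$ that contains all steep points of $\Lambda$ of height at most $R$.

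**Lemma 5.2 (Exponential Contraction).**
*There is $\lambda<1$ with the following property. Let $\Phi$ be a branch of length at least $q_n$ that some point of the base of a box survives. If $w$ is in this box and $\pi(w)\notin U_i$, then $\|D\Phi(w)\|\lesssim\lambda^{n-i}$.*

*Proof.* We may assume that the surviving point is not on the orbit of $0$. Let $m\ge i$ be large, with $6q_{m+1}\le q_n$. The surviving point visits $I_m$ at some time $s\in[4q_{m+1},6q_{m+1}]$. So an $m$-passage ends at time $s$ and begins no earlier than $q_{m+1}$.

If $\Phi_s(w)\in Z_m$, then Lemma 4.3 gives $\pi(w)\in U_m\subset U_i$, which is excluded. By Lemma 5.1, the orbit of $w$ is therefore steep at some time in $(q_{m+1},6q_{m+1}]$. These time intervals are disjoint for values of $m$ that differ by at least $6$. Each contributes a definite factor by Corollary 3.2(b), and no step expands. ∎

**Proposition 5.3 (Shrinking of Hoglets).**
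*If $0$ does not survive the branch $\Phi$, then $\Phi(\Sigma)$ has bounded hyperbolic diameter. For all branches of length $k$, the diameter of $\pi\Phi(\Sigma)$ tends to $0$ uniformly as $k\to\infty$. The diameters of the hoglets tend to $0$ as their generations tend to infinity.*

*Proof.* Let $t\le k$ be the number of steps that $0$ survives, and let $q_n\le t+1<q_{n+1}$. Cut $S$ at $w_j$, where $j=n+O(1)$, into an upper part $S^+$ and a lower part $S^-$. We choose $j$ so that $S^-\subset D(0,a_n/2)$ and $\pi(S^-)\subset\frac12D_n$.

The segment between $w_{i-1}$ and $w_i$ has bounded length and projects outside $U_i$. So Lemma 5.2 shows that $\Phi_t(S^+)$ has bounded hyperbolic length.

Suppose $t<k$. By Proposition 4.2, on $S^-$ we have $\pi\Phi_{t+1}=\chi\pi$, where $\chi$ is a univalent branch of $f^{-(t+1)}$ on $D_n$ that omits $0$. By Koebe's theorem and Lemma 4.1, the curve $\pi\Phi_{t+1}(S^-)$ has bounded length in the metric $|dz|/|z|$.

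The curve $\Phi_t(S^-)$ lies in a fixed Stolz angle at $\Phi_t(0)$, and this point dies in the next step. Since $\tau$ is small, Corollary 3.2(a) shows that all of $\Phi_{t+1}(S^-)$ is steep. On steep points, the hyperbolic metric is comparable to $|dz|/|z|$ by Lemma 4.1. So $\Phi_{t+1}(S)$ has bounded hyperbolic length. This proves the first assertion.

If $k-t$ is large, then $\pi\Phi(\Sigma)$ is small by Lemma 2.4(a). If $t$ is large, apply Koebe's theorem to the branch of $f^{-t}$ on $D_n$. Together with the bound for $S^+$, it gives
$$\operatorname{diam}\pi\Phi_t(\Sigma)\lesssim\operatorname{dist}(\pi\Phi_t(w_j),H),$$
and the right side is small by (3.3). A bounded number of further pull-backs keeps a small connected set small. This proves the second assertion.

Finally, $X=\Lambda\setminus G(\mathbb H)$ lies in $\Sigma$, and $\pi$ maps $X\cup\{0\}$ homeomorphically onto $-H$. The map $\pi\Phi$ extends continuously to $\Sigma\cup\{0\}$, since its cluster set at $0$ is connected and lies in $f^{-k}(0)$. So $\pi\Phi(X\cup\{0\})$ is a hoglet of generation $k+1$, and all such hoglets arise in this way. ∎

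We call $\pi\Phi(Q)$ a *piece of depth $k$* when $Q$ is a box and $\Phi$ has length $k$. Pieces need not be small, but their size is accounted for by a few hoglets.

**Theorem 5.4 (Pieces Lie Near Few Hoglets).**
*There is an integer $N$ such that, for every $\epsilon>0$, every piece of sufficiently large depth lies in the $\epsilon$-neighborhood of a union of at most $N$ hoglets.*

*Proof.* Fix a large $n$ and put $L=10q_{n+1}$. Let $Q_0=Q,Q_1,\dots,Q_k$ be boxes such that each step of $\Phi$ maps one into the next, at distance at least $1$ from its vertical sides. Call a time $t\le k-L$ *long* if some point of the base of $Q_t$ survives the next $L$ steps.

*Case 1: there is no long time.* The points $v_1,\dots,v_L$ cut the base of $Q$ into at most $C(n)$ intervals, and each dies within $L$ steps. Every point of $Q$ sees one of them with harmonic measure at least $c(n)$. By Lemma 2.4(b), the piece is within $C(n)\varepsilon_k$ of at most $C(n)$ hoglets of generations at least $k-L$. It is connected, so by Proposition 5.3 its diameter tends to $0$ as $k\to\infty$, for fixed $n$. It is then close to a single hoglet.

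*Case 2: there is a last long time $t_0$.* A surviving point visits $I_n$ at a time $s\in[t_0+3q_{n+1},t_0+5q_{n+1}]$. So an $n$-passage $W$ ends at time $s$. Let $\Phi'$ be the rest of the branch. Its length $k'$ is at least $5q_{n+1}$.

Put $W_j=\Psi_n\circ\dots\circ\Psi_{j+1}$ for $m_0<j<n$, and $W_n=\mathrm{id}$. By Lemma 5.1, the set $\Phi_s(Q)$ is covered by

1. boundedly many images of integer translates of $\Sigma$ under final parts of $W$, coming from the first $L_0$ steps;
2. the sets $W_j(\Sigma)$ for $m_0<j\le n$;
3. the set $Z_n$.

Consider the sets in item 2 with $j\le n-2$. The point $\Psi_{j+1}(0)=u_{j+1}$ does not survive $\Psi_{j+2}$. So $W_j(\Sigma)$ has bounded hyperbolic diameter by Proposition 5.3.

By (3.3), the point $\Psi_{j+1}(w_j)$ is at bounded distance from $w_{j+1}$. The geodesic between them projects outside $U_{j+O(1)}$. Lemma 5.2 therefore gives
$$d_{\mathbb H}\bigl(W_j(w_j),W_{j+1}(w_{j+1})\bigr)\lesssim\lambda^{n-j}.$$
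Summing over $j$, we see that all these sets lie in one ball of bounded radius about $w_n\in\Sigma$. By Lemma 2.4(a), $\pi\Phi'$ maps this ball to within $C\varepsilon_{k'}$ of $\pi\Phi'(\Sigma)$.

Thus the images under $\pi\Phi'$ of the sets in items 1 and 2 are within $C\varepsilon_{k'}$ of boundedly many sets $\pi\Phi''(\Sigma)$, where $\Phi''$ has length at least $k'$. Each of these sets meets a hoglet, and each is small for large $n$ by Proposition 5.3.

It remains to treat $Z_n$. Let $I$ be the interval of combinatorial radius $3\eta_n$ about $0$. It lies in the base of $Q_s$, and every point of $Z_n$ sees it with harmonic measure bounded below.

The time $s$ is not long. So apart from cut points, each point of $I$ dies within $L$ steps, unless the branch ends first. Since $L=10q_{n+1}$, the points $v_1,\dots,v_L$ cut $I$ into a number of intervals that is bounded independently of $n$. By Lemma 2.4(b), $\pi\Phi'(Z_n)$ is within $C\varepsilon_{k'}$ of boundedly many hoglets.

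The number of hoglets used in Case 2 does not depend on $n$, and all errors there tend to $0$ as $n\to\infty$. Given $\epsilon$, we choose first $n$ for Case 2, and then $k$ for Case 1. ∎

## 6. Fibers and Arcs

Let $z\in K\setminus T$, and choose a lift $\tilde z\in\mathbb H$. All the points $\tilde z_k=G^{-k}(\tilde z)$ are defined and have heights less than $R$. Let $Q_k$ be the box centered at $\operatorname{Re}\tilde z_k$. The pieces $P_k=\pi G^k(Q_k)$ are nested neighborhoods of $z$. We call $\bigcap\overline{P_k}$ the *fiber* of $z$.

**Theorem 6.1 (Trivial Fibers Outside the Hoglets).**
*The fiber of every $z\in K\setminus T$ is $\{z\}$.*

*Proof.* By Proposition 5.3, a Hausdorff limit of hoglets is a hoglet or a point. So Theorem 5.4 shows that the fiber lies in a union of at most $N$ hoglets and points. Since $z$ is in no hoglet, it is an isolated point of the fiber. The fiber is connected, so it equals $\{z\}$. ∎

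**Theorem 6.2 (Neutral Julia Sets Are Arcwise Connected).**
*For every quadratic polynomial with an irrationally indifferent fixed point, the Julia set $J$ and the filled-in Julia set $K$ are arcwise connected.*

*Remark.* For $K$, and hence for $J=K$ in the Cremer case, only Theorems 2.1 and 2.2 are quoted. For $J$ in the Siegel case we also use Lim's theorem [Li] that $H$ is then a closed Jordan disk or a one-sided hairy Jordan disk. It implies that $\partial H$ is arcwise connected.

*Proof.* We begin with $K$. Every hoglet is arcwise connected by Theorem 2.1. A connected finite union of arcwise connected compact sets is arcwise connected. This applies to each $T_k$, so $T$ is arcwise connected.

Let $z\in K\setminus T$. Let $E_k$ be the cluster set of $\pi G^k$ on the base of $Q_k$. It is a continuum in $\partial T_k\cap\overline{P_k}$. The base of $Q_{k+1}$ contains an even interval, and $G$ maps this interval into the base of $Q_k$. Hence $E_k\cap E_{k+1}\ne\emptyset$.

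Let $B_k$ be the union of the hoglets of generations at most $k$ that meet $E_k$. This set is arcwise connected and contains $E_k$. By Theorem 6.1, the sets $E_k$ converge to $z$. Since $z\notin T$, the generations of the hoglets in $B_k$ tend to infinity. By Proposition 5.3, the sets $B_k$ converge to $z$ as well.

Choose points $e_k\in E_k\cap E_{k+1}$, and join $e_{k-1}$ to $e_k$ within $B_k$. The concatenation of these paths extends continuously to a path from $T$ to $z$. So $K$ is path connected, and therefore arcwise connected.

For $J$, note that $\partial T_k=f^{-k}(\partial H)$ is connected and is the union of the boundaries of the hoglets in $T_k$. Moreover, $J\cap T=\bigcup\partial T_k$. The same proof therefore applies with every hoglet replaced by its boundary. ∎

**Corollary 6.3 (Cremer Julia Sets Are Dendroids).**
*Any two points in the Julia set of a quadratic polynomial with a Cremer fixed point are joined by exactly one arc in the Julia set. Every subcontinuum of the Julia set is arcwise connected.*

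*Proof.* The Julia set has empty interior and does not separate the plane. So any two of its subcontinua have connected intersection. Together with Theorem 6.2, this gives both assertions. ∎

Theorem 5.4 also controls the impressions of external rays.

**Corollary 6.4 (Impressions and Local Connectivity).**
*The impression of every external ray is a point or lies in a union of at most $N$ hoglets. Every point of $J\setminus T$ is the landing point of a ray with degenerate impression, and has a basis of connected neighborhoods in $J$.*

*Proof.* Let $\beta\colon\mathbb H\to\pi^{-1}(\mathbb C\setminus K)$ be the lifted inverse Böttcher map, normalized so that $\beta(\zeta+1)=\beta(\zeta)+1$ and $\beta(\zeta)=G(\beta(2\zeta))$. The function $\beta(\zeta)-\zeta$ is bounded for $1\le\operatorname{Im}\zeta\le2$, by periodicity. Since $G(w)-w/2$ is bounded, the functional equation extends this bound to $0<\operatorname{Im}\zeta\le2$.

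So if $R$ was chosen large enough, then $\pi\beta$ maps every half-disk of radius $2^{-k}$ centered on $\mathbb R$ into a piece of depth $k$. As in the proof of Theorem 6.1, each impression lies in a union of at most $N$ hoglets and points. An impression is connected, so the first assertion follows.

Let $z\in J\setminus T$. It lies in some impression, and every impression containing it equals $\{z\}$. The corresponding angles form a compact set. By upper semicontinuity, we can cover this set by finitely many open intervals centered in it, such that the impressions over these intervals are all close to $z$. The union of these impressions is connected. The impressions of the remaining angles form a closed set that omits $z$. So we have found a small connected neighborhood of $z$ in $J$. ∎
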